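\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{nota}{Notation}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{exem}{Example}

\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\G}{\Gamma}
\newcommand{\En}{\mathcal E}
\newcommand{\acts}{\curvearrowright}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\ton}{\underset{n\to\infty}{\longrightarrow}}

\title{Insertion-tolerance and strong indistinguishability\\ in percolation theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the heavy clusters of any invariant insertion-tolerant bond percolation on any quasi-transitive graph are strongly indistinguishable in the sense of Martineau. On Cayley graphs, where heavy means infinite, this was known for those percolations that are factors of i.i.d.\ processes. Without unimodularity, even the classic form of the statement is new: it answers a question of Lyons and Schramm, which Tang had settled in the Bernoulli case. We deduce that, on a non-amenable Cayley graph, the cluster equivalence relation of an insertion-tolerant percolation with infinite clusters is strongly ergodic on its infinite locus if and only if the action on the tail $\sigma$-algebra is strongly ergodic. The proof rests on a Dirichlet form built from edge insertions.
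\end{abstract}

\section*{Introduction}

Percolation theory studies the connected components, or clusters, of a random subgraph. When the ambient graph is non-amenable, infinitely many infinite clusters may coexist. Lyons and Schramm \cite{ls} proved that no invariant property can tell them apart, under two hypotheses: the symmetry group is unimodular, and the percolation is \emph{insertion-tolerant}, which means that opening an edge sends events of positive probability to events of positive probability. Other tolerance conditions have since been used to treat spanning forests and loop models \cite{ept,hn,timar}. In orbit equivalence theory, indistinguishability becomes the ergodicity of the cluster equivalence relation on its infinite locus \cite{gl}.

Martineau \cite{m} introduced \emph{strong indistinguishability}, which deals with sequences of properties that are only asymptotically constant on clusters. He proved that, if the underlying action is strongly ergodic, this notion is equivalent to the strong ergodicity of the cluster relation on its infinite locus. Using a theorem of Chifan and Ioana \cite{ci} on Bernoulli shifts, he deduced that it holds in the non-uniqueness phase of Bernoulli percolation on Cayley graphs. The same argument applies to any factor of an i.i.d.\ process whose clusters are indistinguishable and non-hyperfinite; Cs\'oka, Mester and Pete \cite{cmp} recently gave a probabilistic proof of this for a class of groups that includes free groups. These results rely on an underlying product measure, which an insertion-tolerant percolation need not have.

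Less is known when unimodularity fails. Vertices then carry weights, and infinite clusters of finite total weight can be distinguished. Lyons and Schramm asked whether the remaining ones, called \emph{heavy}, are indistinguishable for every insertion-tolerant percolation \cite[Question 3.17]{ls}. Tang \cite{tang} proved this for Bernoulli percolation and left the general case open. We are not aware of a later solution.

In this paper, we show that insertion-tolerance alone is enough for both problems. \emph{On every quasi-transitive graph, the heavy clusters of every invariant insertion-tolerant percolation are strongly indistinguishable}: this is Theorem~\ref{main}. We assume no independence, ergodicity, unimodularity or deletion-tolerance, and no uniform bound on the cost of an insertion. In particular, the question of Lyons and Schramm has a positive answer (Corollary~\ref{classic}). On Cayley graphs, the property that Martineau's theorem characterizes is thus automatic for insertion-tolerant percolations, and Theorem~\ref{erg} determines when their cluster relation is strongly ergodic.

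The new difficulty is that the $n$-th property of a sequence may be more and more sensitive to remote edges. We rule this out by means of a Dirichlet form on the configuration space: the non-amenability of the clusters forces the sequence to be uniformly stable under the associated semigroup. The idea comes from operator algebras. It is a commutative version of Peterson's argument with closable derivations \cite{pet}, which is related to the spectral gap argument of Popa \cite{popa} used in \cite{ci}. Once stability is known, we conclude with a transient random walk, in the spirit of \cite{ls}.

\vspace{0.3cm}

The proof of Theorem~\ref{main} takes for granted only the Mass Transport Principle and the basic theory of Dirichlet forms. The first section sets up the percolation framework. The second one studies the geometry of heavy clusters, and the third one introduces the Dirichlet form. The last section proves strong indistinguishability and draws its consequences for orbit equivalence.

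\subsubsection*{Terminology}

We write $A\Subset B$ if $A$ is a finite subset of $B$, and $t_+$ for $\max(t,0)$. All functions are real-valued and measurable. The norm of $L^2(\Pp)$ is denoted by $\|\cdot\|_2$.

\section{Percolation}

\subsection{General definitions}

Let $\mathcal G=(V,E)$ be an infinite, connected, locally finite graph. Multiple edges are allowed, loops are not. Let $\G$ be a closed group of automorphisms of $\mathcal G$ that has finitely many orbits on $V$. We fix a set $O$ containing one vertex of each orbit, and denote the maximal degree by $D$.

The \emph{weight} $w(v)\in(0,\infty)$ of a vertex is the measure of its stabilizer, for a fixed left Haar measure on $\G$. Each element of $\G$ multiplies all weights by the same constant. A set of vertices is \emph{heavy} if its total weight is infinite. If $\G$ is unimodular, for instance if it is a countable group acting on one of its Cayley graphs, then $w$ takes finitely many values and heavy means infinite.

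\begin{thm}[Mass Transport Principle, {\cite[Section 3]{blps}}]
If $M:V\times V\to[0,\infty]$ is invariant under the diagonal action of $\G$, then
\begin{equation}\label{mtp}
\sum_{o\in O}\sum_{v\in V}M(o,v)=\sum_{o\in O}\sum_{v\in V}\frac{w(v)}{w(o)}\,M(v,o).
\end{equation}
\end{thm}

Let $\Sigma$ be a standard Borel space with a Borel action of $\G$, and set $X:=\{0,1\}^E\times\Sigma$. A \emph{percolation} is a $\G$-invariant probability measure $\Pp$ on $X$. If $x=(\omega,\sigma)$, the edges with $\omega_e=1$ are \emph{open}, and $\sigma$ is the \emph{scenery}. Usual bond percolation is the case where $\Sigma$ is a point. The \emph{clusters} of $x$ are the components of the graph formed by $V$ and the open edges. We denote by $d_x$ the distance in this graph, and write $u\conn v$ if $d_x(u,v)<\infty$. The number of heavy clusters is $N(x)$.

A family $(f_v)_{v\in V}$ of functions on $X$ is \emph{equivariant} if, for all $\gamma$ and $v$, one has $f_{\gamma v}(\gamma x)=f_v(x)$ almost surely. The same word is used for families indexed by pairs of vertices. If $(M_{uv})$ is equivariant and non-negative, then \eqref{mtp} applies to $\Ee[M_{uv}]$. In particular, if $\sum_vM_{uv}\le1$ for all $u$, then almost surely
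\begin{equation}\label{finite}
\forall v\in V,\quad\sum_uw(u)M_{uv}<\infty.
\end{equation}

\subsection{Insertion-tolerance}

For $F\Subset E$, let $x^F$ be obtained from $x$ by opening the edges of $F$, the scenery being unchanged. We set $x^e:=x^{\{e\}}$ and $\Pi^e:x\mapsto x^e$.

\begin{defi}
A percolation is \emph{insertion-tolerant} if, for every edge $e$ and every Borel set $B$ with $\Pp[B]>0$, one has $\Pp[\Pi^e(B)]>0$.
\end{defi}

Equivalently, for every $F\Subset E$, the law of $x^F$ is absolutely continuous with respect to $\Pp$.

\begin{exem}
Bernoulli percolation of parameter $p\in(0,1)$ is insertion-tolerant. It remains so if the scenery gives each edge two independent uniform labels, one in $[0,p)$ and one in $[p,1]$. Keeping the first label on open edges and the second one on closed edges yields the standard coupling, which is thus covered by our framework.
\end{exem}

\textsc{In the rest of the paper, $\Pp$ is an insertion-tolerant percolation.}

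\vspace{0.3cm}

On the set $X_e:=\{\omega_e=0\}$, the map $\Pi^e$ is injective. Let $m_e$ be the largest measure on $X_e$ that is below both $B\mapsto\Pp[B]$ and $B\mapsto\Pp[\Pi^e(B)]$. The first of these two measures is absolutely continuous with respect to the second one, so that
\begin{equation}\label{me}
m_e\le\Pp,\qquad \Pi^e_*m_e\le\Pp,\qquad m_e\text{ is equivalent to }\Pp_{|X_e}.
\end{equation}
Moreover, $\gamma_*m_e=m_{\gamma e}$. Set
$$\nabla_ef(x):=f(x^e)-f(x).$$
By \eqref{me}, the operator $\nabla_e:L^2(\Pp)\to L^2(m_e)$ has norm at most $2$. A function is \emph{local} if it depends only on the scenery and on finitely many edges. Bounded local functions are dense in $L^2(\Pp)$.

The following lemma is a variant of a classic argument of Newman and Schulman \cite{ns}.

\begin{lem}\label{number}
Almost surely, $N(x^F)=N(x)$ for every $F\Subset E$, and $N(x)\in\{0,1,\infty\}$.
\end{lem}

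\begin{proof}
Let $f$ be the indicator function of $\{N=j\}$, where $0\le j\le\infty$. Approximating $f$ by local functions shows that $\|\nabla_ef\|_{L^2(m_e)}$ tends to $0$ as $e$ leaves every finite set. This norm is constant on each orbit of edges, and these orbits are infinite, so it is zero. By \eqref{me}, $f(x^e)=f(x)$ almost surely, and the first assertion follows by induction on $|F|$. If $2\le N(x)<\infty$, opening a path between two heavy clusters decreases $N$, so this case has probability zero.
\end{proof}

\begin{nota}
We denote by $H_v$ the event ``$N=\infty$ and the cluster of $v$ is heavy''. By Lemma~\ref{number}, for almost every $x\in H_v$, all the $x^F$ belong to $H_v$.
\end{nota}

\subsection{Cluster indistinguishability}

A \emph{property} is a Borel map $P:X\times V\to\{\text{true},\text{false}\}$ that is invariant under the diagonal action of $\G$. It is a \emph{cluster property} if each $P(x,\cdot)$ is constant on the clusters of $x$.

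\begin{defi}
A sequence $(P_n)$ of properties is an \emph{asymptotic cluster property} if, for all vertices $u$ and $v$,
$$\Pp[u\conn v\text{ and }P_n(x,u)\ne P_n(x,v)]\ton0.$$
The heavy clusters are \emph{strongly indistinguishable} if, for every asymptotic cluster property and all vertices $u$ and $v$,
$$\Pp[\text{the clusters of $u$ and $v$ are heavy and }P_n(x,u)\ne P_n(x,v)]\ton0.$$
\end{defi}

\begin{rem}
On Cayley graphs, this is the Strong Indistinguishability Property of \cite{m}. Asymptotic cluster properties are first defined there by means of rerootings; the equivalence with the definition above is \cite[Proposition 3.13]{m}. Passing from pairs of vertices to finite sets only takes a union bound.
\end{rem}

\section{Geometry of heavy clusters}

This section shows that, when $N=\infty$, heavy clusters satisfy an isoperimetric inequality and are transient. The counting argument goes back to Burton and Keane \cite{bk}. Its adaptation to weights is close to the work of Chen, Terlov and Tserunyan on nonvanishing ends \cite{ctt}, and transience was proved for Bernoulli percolation in \cite{tang}. We give complete proofs because we need a specific form of the inequality and cannot delete edges.

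\subsection{Forks}

A set of vertices is \emph{thick} if, for some $c>0$, it contains infinitely many vertices of weight at least $c$.

\begin{lem}\label{thick}
Almost surely, every heavy cluster is thick.
\end{lem}

\begin{proof}
In a cluster that is not thick, the weight attains its maximum on a non-empty finite set. Let each vertex of such a cluster spread a unit mass uniformly on this set. By \eqref{finite}, the cluster has finite total weight.
\end{proof}

\begin{defi}
Let $r\ge1$ be an integer. For $u\in V$, set $K_u:=\{v:d_x(u,v)\le r\}$. The \emph{branches} of $u$ are the components that remain when $K_u$ is removed from the cluster of $u$. A branch of $u$ is \emph{large} if it contains infinitely many vertices of weight at least $w(u)/r$. The vertex $u$ is an \emph{$r$-fork} if it has at least three large branches. We denote by $W_r$ the set of $r$-forks and, for $\tau>0$, we set
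$$W_{r,\tau}:=\{u\in W_r:w(u)/r>\tau\}.$$
\end{defi}

We will often use that removing a finite set from a connected locally finite graph leaves finitely many components.

\begin{lem}\label{branch}
Fix $r$. Almost surely, for Lebesgue-almost every $\tau>0$, every large branch of every $u\in W_{r,\tau}$ contains infinitely many vertices of $W_{r,\tau}$.
\end{lem}

\begin{proof}
If $w(z)>\tau$ and the cluster of $z$ meets $W_{r,\tau}$, let $q^\tau(z,\cdot)$ be the uniform probability measure on the vertices of $W_{r,\tau}$ that are $d_x$-closest to $z$. Otherwise, set $q^\tau(z,\cdot):=0$. The family
$$M_{zy}:=\frac1{w(z)}\int_0^\infty q^\tau(z,y)\,d\tau$$
is equivariant, and $\sum_yM_{zy}\le1$. By \eqref{finite}, almost surely, for almost every $\tau$, the sum $\sum_zq^\tau(z,y)$ is finite for all $y$.

Fix such a $\tau$. Let $B$ be a large branch of some $u\in W_{r,\tau}$. For infinitely many $z\in B$, the measure $q^\tau(z,\cdot)$ has mass $1$. Assume that $z\in B$, $y\notin B$ and $q^\tau(z,y)>0$. A $d_x$-geodesic from $z$ to $y$ contains some $k\in K_u$, and
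$$d_x(z,k)+d_x(k,y)=d_x(z,y)\le d_x(z,u)\le d_x(z,k)+r.$$
Hence $d_x(u,y)\le2r$. If $B\cap W_{r,\tau}$ were finite, a finite set of vertices would thus receive an infinite $q^\tau$-mass, which is excluded.
\end{proof}

\begin{lem}\label{forks}
Almost surely on $H_v$, the vertex $v$ is an $r$-fork for all large enough $r$.
\end{lem}

\begin{proof}
By insertion-tolerance, we may assume that the conclusions of Lemmas~\ref{thick} and~\ref{branch} hold for every $r$ and every $x^F$, including $x$ itself. Let $C$ be the cluster of $v$ in $x\in H_v$. For $K\Subset V$, let $n(K)$ be the number of thick components of $C\setminus K$. It is positive, finite and non-decreasing in $K$. We claim that it is unbounded.

Let $K\Subset C$. Choose two other heavy clusters, and let $F$ be the union of two paths of $\mathcal G$ joining $v$ to them. In the rest of this paragraph, the sets $K_u$, the branches and the forks are those of $x^F$. Take $r$ so large that $K_v$ contains $K$ and the endpoints of the edges of $F$, and that each of our three clusters has infinitely many vertices of weight at least $w(v)/r$. Each branch of $v$ then lies in a single cluster of $x$, and each of our three clusters contains a large one. So $v$ is an $r$-fork, with a large branch $B$ that is a component of $C\setminus K_v$. By Lemma~\ref{branch}, $B$ contains an $r$-fork $u$ such that $K_u\cap K_v=\emptyset$. The connected set $K_v$ lies in a single branch of $u$, so two large branches of $u$ avoid it. Together with $K_u$, they form a connected set that avoids $K_v$, and is therefore included in $B$. Thus $B\setminus K_u$ has at least two thick components, and $n(K_v\cup K_u)>n(K_v)\ge n(K)$. This proves the claim.

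Back in $x$, choose $K\Subset C$ with $n(K)\ge3$. For $r$ large enough, $K_v$ contains $K$ and each thick component of $C\setminus K$ contains a large branch of $v$.
\end{proof}

\subsection{An isoperimetric inequality}

\begin{prop}\label{iso}
Fix $r$ and set $a_u:=1_{u\in W_r}$. There exist a constant $\kappa$ and an equivariant non-negative family $(b_{uv})$ such that $\sum_vb_{uv}\le1$, that $b_{uv}=0$ unless $u\conn v$, and that almost surely
\begin{equation}\label{I}
\forall S\Subset V,\quad\sum_{u\in S}w(u)a_u\le\kappa\sum_{u\in S}\sum_{v\notin S}w(u)b_{uv}.
\end{equation}
\end{prop}

\begin{proof}
Let $M$ be the maximal cardinality of a ball of radius $2r$ in $\mathcal G$. A vertex has at most $M$ branches. For $u\in W_{r,\tau}$ and a large branch $B$ of $u$, consider the vertices $v\in B\cap W_{r,\tau}$ with $d_x(u,v)>3r$, and call \emph{targets} of $(u,B)$ those that are $d_x$-closest to $u$. Let $b^\tau_{u\cdot}$ be the measure that, for each large branch $B$, spreads a mass $1/M$ uniformly on the targets of $(u,B)$, if there are any. If $u\notin W_{r,\tau}$, set $b^\tau_{u\cdot}:=0$. The family
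$$b_{uv}:=\frac r{w(u)}\int_0^\infty b^\tau_{uv}\,d\tau$$
has all the required properties, except perhaps \eqref{I}.

Fix $S\Subset V$ and a value of $\tau$ for which the conclusion of Lemma~\ref{branch} holds, so that targets always exist. Let $S'$ be a maximal subset of $S\cap W_{r,\tau}$ whose points are at pairwise $d_x$-distance greater than $2r$. Then $|S'|\ge|S\cap W_{r,\tau}|/M$, and the sets $K_u$, for $u\in S'$, are disjoint.

At least half of the points of $S'$ have at most two branches meeting $S'$. Indeed, working in one cluster at a time, contract each of these sets $K_u$ to a marked vertex, and take a minimal finite tree containing the marked vertices. Its leaves are marked. If three branches of $u$ meet $S'$, the corresponding marked vertex has degree at least $3$ in the tree. The assertion follows, since a finite tree has no more vertices of degree at least $3$ than leaves.

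If $u\in S'$ has at most two branches meeting $S'$, it has a large branch $B$ that avoids $S'$. No target $v$ of $(u,B)$ belongs to $S$. Otherwise, by maximality, some $u'\in S'$ would satisfy $d_x(v,u')\le2r$. As $d_x(u,v)>3r$, a geodesic from $v$ to $u'$ would avoid $K_u$, and $u'$ would belong to $B$. Therefore $\sum_{v\notin S}b^\tau_{uv}\ge1/M$ for such a $u$, and
$$|S\cap W_{r,\tau}|\le2M^2\sum_{u\in S}\sum_{v\notin S}b^\tau_{uv}.$$
Integrating over $\tau$ gives \eqref{I} with $\kappa=2M^2$.
\end{proof}

Inequality \eqref{I} is linear in $(a,b)$, so it survives averaging. This is why we state its functional form for arbitrary numbers.

\begin{lem}\label{coarea}
Let $(a_u)$ and $(b_{uv})$ be non-negative numbers that satisfy \eqref{I} and $\sum_vb_{uv}\le1$. If $h:V\to[0,\infty)$ is such that $\sum_uw(u)h(u)<\infty$, then
$$\sum_uw(u)a_uh(u)\le\kappa\sum_{u,v}w(u)b_{uv}\big(h(u)-h(v)\big)_+.$$
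\end{lem}

\begin{proof}
By monotone convergence on the left and dominated convergence on the right, \eqref{I} extends to every set $S$ of finite total weight. Apply it to $S=\{h>\lambda\}$ and integrate over $\lambda>0$.
\end{proof}

\subsection{Transience}

Given $x$, consider the Markov chain $(Z_k)$ on $V$ with transition probabilities
$$p_x(u,v):=\frac1{2D}\min\left(1,\frac{w(v)}{w(u)}\right)$$
if $u$ and $v$ are joined by an open edge. With the remaining probability, which is at least $1/2$, the chain stays put. It is reversible with respect to $w$. We denote by $\mathbf P_{x,u}$ its law when started at $u$, and set $G_x(u,v):=\sum_{k\ge0}p_x^k(u,v)$. By reversibility,
\begin{equation}\label{green}
G_x(u,v)=\frac{w(v)}{w(u)}\,G_x(v,u)\le\frac{w(v)}{w(u)}\,G_x(u,u).
\end{equation}

\begin{prop}\label{transient}
Almost surely on $H_u$, the chain started at $u$ is transient.
\end{prop}

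\begin{proof}
Fix $r$, and take $a$, $b$ and $\kappa$ from Proposition~\ref{iso}. Set $h_k(v,z):=\frac1k\sum_{j<k}p^j_x(v,z)$ if $v$ is recurrent, and $h_k(v,z):=0$ otherwise. For each $o\in O$, apply Lemma~\ref{coarea} to the finitely supported function $h_k(\cdot,o)$. Divide by $w(o)$, take expectations and sum over $o$. By \eqref{mtp}, we get
$$\sum_{o\in O}\Pp[o\text{ is a recurrent $r$-fork}]\le\kappa\sum_{o\in O}\Ee\Big[\sum_vb_{ov}\sum_z\big(h_k(o,z)-h_k(v,z)\big)_+\Big].$$
If $o$ is recurrent and $o\conn v$, the chain started at $o$ hits $v$ at a finite time $\theta$. By the strong Markov property, the sum over $z$ is then at most the $\mathbf P_{x,o}$-expectation of $\min(1,\theta/k)$. By dominated convergence, the right-hand side tends to $0$ as $k\to\infty$. So almost surely no fork is recurrent, and Lemma~\ref{forks} concludes.
\end{proof}

\section{A Dirichlet form}

\subsection{The semigroup}\label{semigroup}

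Endow $Y:=X\times E$ with the $\G$-invariant measure $m:=\sum_em_e\otimes\delta_e$. For $f\in L^2(\Pp)$, define two functions on $Y$ by
$$\nabla f(x,e):=\nabla_ef(x)\qquad\text{and}\qquad\overline f(x,e):=\frac{f(x)+f(x^e)}2.$$
By \eqref{me}, they are well defined $m$-almost everywhere. They satisfy the Leibniz rule
\begin{equation}\label{leibniz}
\nabla(fg)=\overline f\,\nabla g+\overline g\,\nabla f.
\end{equation}
On $\mathcal D:=\{f\in L^2(\Pp):\nabla f\in L^2(m)\}$, set
$$\En(f,g):=\int\nabla f\,\nabla g\,dm\qquad\text{and}\qquad\En(f):=\En(f,f).$$
The domain $\mathcal D$ is dense, as it contains the bounded local functions. The form is closed, as each $\nabla_e$ is bounded. Truncating $f$ to $[0,1]$ does not increase $|\nabla f|$. Thus $\En$ is a Dirichlet form, and the following standard result applies to it.

\begin{thm}[{\cite[Theorems 1.3.1 and 1.4.1]{fot}}]
There is a unique non-negative self-adjoint operator $\Delta$ on $L^2(\Pp)$ such that $\mathcal D$ is the domain of $\Delta^{1/2}$ and $\En(f)=\|\Delta^{1/2}f\|_2^2$. The operators $Q_s:=e^{-s\Delta}$ send $[0,1]$-valued functions to $[0,1]$-valued functions.
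\end{thm}

In particular, $Q_s$ preserves positivity. By uniqueness, it commutes with $\G$, so it maps equivariant families to equivariant families. One may think of it as a Glauber dynamics, but no process will be needed.

\begin{nota}
For $t\in(0,\infty]$, let $\|\cdot\|$ be the norm of $L^2((0,t)\times Y,ds\otimes m)$. For $f\in L^2(\Pp)$, we define on $(0,t)\times Y$
$$T_tf(s,\cdot):=\sqrt2\,\nabla Q_sf\qquad\text{and}\qquad\widehat f(s,\cdot):=\overline{Q_sf}.$$
Jointly measurable versions exist, since $s\mapsto Q_sf$ is continuous.
\end{nota}

For $t<\infty$, the spectral theorem gives
\begin{equation}\label{spectral}
\|f-Q_tf\|_2^2\le\|f\|_2^2-\|Q_tf\|_2^2=\|T_tf\|^2\qquad\text{and}\qquad\En(Q_tf)\le\frac{\|f\|_2^2}{2t}.
\end{equation}
Hence $T_t$ is a linear contraction and, for any fixed $f$, $\|T_tf\|$ tends to $0$ with $t$.

We also need the Mass Transport Principle on $Y$. Let $(\Phi_v)$ be an equivariant family of non-negative functions on $(Y,m)$. Applying \eqref{mtp} to $M(v,z):=\frac12\sum_{e\ni z}\int\Phi_v(x,e)\,dm_e(x)$ yields
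\begin{equation}\label{mtpY}
\sum_{o\in O}\int\Phi_o\,dm=\frac12\sum_{o\in O}\sum_{e\ni o}\int\sum_v\frac{w(v)}{w(o)}\,\Phi_v(x,e)\,dm_e(x).
\end{equation}

\subsection{A lemma on products}

The next lemma says that, for small $t$, the operator $T_t$ almost commutes with multiplication by a fixed function. What matters is that the error does not depend on $f$. It is a semigroup counterpart of Peterson's estimates for resolvents \cite{pet}.

\begin{lem}\label{product}
If $a$ and $f$ take their values in $[0,1]$ and $t<\infty$, then
$$\|T_t(af)-\widehat a\,T_tf\|\le3\,\|T_ta\|^{1/2}.$$
\end{lem}

\begin{proof}
Set $a_s:=Q_sa$, $f_s:=Q_sf$ and $\psi_s:=Q_s(af)-a_sf_s$, so that $|\psi_s|\le1$. By \eqref{leibniz}, the bounded elements of $\mathcal D$ form an algebra. For $s>0$, it contains $a_s$, $f_s$ and $\psi_s$, and
\begin{equation}\label{gradpsi}
\nabla\psi_s=\nabla Q_s(af)-\overline{a_s}\,\nabla f_s-\overline{f_s}\,\nabla a_s.
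\end{equation}
The curves $a_s$, $f_s$ and $Q_s(af)$ are uniformly bounded and, as curves in $L^2(\Pp)$, they are continuous on $[0,\infty)$ and of class $C^1$ on $(0,\infty)$. The same thus holds for $\psi_s$, whose derivative is $-\Delta Q_s(af)+a_s\Delta f_s+f_s\Delta a_s$. Using \eqref{leibniz} and \eqref{gradpsi}, we obtain
\begin{align*}
\frac12\frac d{ds}\|\psi_s\|_2^2&=-\En(Q_s(af),\psi_s)+\En(f_s,a_s\psi_s)+\En(a_s,f_s\psi_s)\\
&=-\En(\psi_s)+2\int\overline{\psi_s}\,\nabla a_s\,\nabla f_s\,dm.
\end{align*}
Since $\psi_0=0$, integration and the Cauchy--Schwarz inequality give
$$\int_0^t\En(\psi_s)\,ds\le2\int_0^t\!\!\int|\nabla a_s\,\nabla f_s|\,dm\,ds\le\|T_ta\|\,\|T_tf\|\le\|T_ta\|.$$
By \eqref{gradpsi}, we have $T_t(af)-\widehat a\,T_tf=\sqrt2\,\nabla\psi+\widehat f\,T_ta$. The norm of this function is at most $(2\|T_ta\|)^{1/2}+\|T_ta\|$, and $\|T_ta\|\le1$.
\end{proof}

\section{Strong indistinguishability and strong ergodicity}

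In the first three subsections, we fix an asymptotic cluster property $(P_n)$, and denote by $f^n_v$ the indicator function of $H_v\cap\{x:P_n(x,v)\}$. Each family $(f^n_v)_{v\in V}$ is equivariant. Since $H_u$ and $H_v$ coincide on $\{u\conn v\}$, we have
\begin{equation}\label{asym}
\forall u,v\in V,\quad\Pp[u\conn v\text{ and }f^n_u\ne f^n_v]\ton0.
\end{equation}

\subsection{Noise stability}

\begin{prop}\label{stable}
For every $o\in O$,
$$\lim_{t\to0}\ \limsup_{n\to\infty}\ \|f^n_o-Q_tf^n_o\|_2=0.$$
\end{prop}

\begin{proof}
Fix $r$, and take $a$, $b$ and $\kappa$ from Proposition~\ref{iso}. We drop the index $n$ and set $\xi_v:=T_tf_v$, so that $\|\xi_v\|\le1$.

First, we apply the isoperimetric inequality to the gradients. Fix $s\in(0,t)$. As $Q_s$ is linear, continuous and preserves positivity, $(Q_sa_u)$ and $(Q_sb_{uv})$ almost surely satisfy \eqref{I} and $\sum_vQ_sb_{uv}\le1$. By \eqref{me}, for $m$-almost every $(x,e)$, this holds both at $x$ and at $x^e$. It thus holds for $(\widehat a_u)$ and $(\widehat b_{uv})$ evaluated at $(s,x,e)$.

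Let $e$ be an edge with an endpoint $o\in O$. By \eqref{mtpY}, for $m_e$-almost every $x$, the function $h(v):=\xi_v(s,x,e)^2$ satisfies $\sum_vw(v)h(v)<\infty$. Apply Lemma~\ref{coarea} to it, divide by $w(o)$, integrate against $m_e$, and sum over $o$ and $e\ni o$. Using \eqref{mtpY} on both sides and integrating over $s$, we get
\begin{equation}\label{key}
\sum_{o\in O}\|\widehat a_o\,\xi_o\|^2\le\sum_{o\in O}\iint\widehat a_o\,\xi_o^2\,dm\,ds\le\kappa\sum_{o\in O}\sum_{v\in V}\iint\widehat b_{ov}\,(\xi_o^2-\xi_v^2)_+\,dm\,ds.
\end{equation}

Next, we show that the right-hand side is small. Let $L\Subset V$. By the Cauchy--Schwarz inequality and Lemma~\ref{product}, the term indexed by $o$ and $v\in L$ is at most
$$2\,\|\widehat b_{ov}(\xi_o-\xi_v)\|\le2\,\|b_{ov}(f_o-f_v)\|_2+12\,\|T_tb_{ov}\|^{1/2}.$$
On the right, the first summand tends to $0$ as $n\to\infty$, by \eqref{asym}. The second one does not depend on $n$ and tends to $0$ with $t$. For the other terms, set $c_o:=\sum_{v\notin L}b_{ov}$, which takes its values in $[0,1]$. By Lemma~\ref{product} again, the sum of the terms indexed by $o$ and $v\notin L$ is at most
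$$\iint\widehat c_o\,\xi_o^2\,dm\,ds\le\|\widehat c_o\,\xi_o\|\le\|c_o\|_2+3\,\|T_tc_o\|^{1/2}.$$
In \eqref{key}, let $n\to\infty$, then $t\to0$, and then let $L$ increase to $V$. Since $\|c_o\|_2$ tends to $0$, we obtain
$$\lim_{t\to0}\ \limsup_{n\to\infty}\ \|\widehat a_o\,T_tf^n_o\|=0.$$

Finally, write $f_o=a_of_o+(1-a_o)f_o$. By \eqref{spectral} and Lemma~\ref{product},
$$\|f_o-Q_tf_o\|_2\le\|T_tf_o\|\le\|\widehat a_o\,T_tf_o\|+3\,\|T_ta_o\|^{1/2}+\Pp[H_o\cap\{o\notin W_r\}]^{1/2}.$$
The double upper limit of the left-hand side is therefore at most the last term, which tends to $0$ as $r\to\infty$ by Lemma~\ref{forks}.
\end{proof}

\subsection{Inserting an edge}

By Proposition~\ref{stable}, the $f^n_v$ are uniformly close to functions of bounded energy. An edge can have a large effect on such functions only at a set of vertices of bounded total weight, and a transient walk soon leaves this set.

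\begin{prop}\label{pivotal}
For every vertex $u$ and every edge $e$,
$$\Pp[x\in H_u\text{ and }f^n_u(x^e)\ne f^n_u(x)]\ton0.$$
\end{prop}

\begin{proof}
By invariance, we may assume that $u\in O$. Since $x^e=x$ outside $X_e$, it is enough by \eqref{me} to show that
$$I_n:=\int_{H_u}|\nabla_ef^n_u|\,dm_e\ton0.$$
Consider the measure $\nu(dx,dZ):=1_{H_u}(x)\,m_e(dx)\,\mathbf P_{x,u}(dZ)$, whose mass is at most $1$. For $J\ge1$, let $A_J$ be the event that $G_x(u,u)\le J$ and that $Z$ spends at most $J$ units of time at the endpoints of $e$. By Proposition~\ref{transient}, $\nu(A_J^c)$ tends to $0$ as $J\to\infty$.

Fix $t>0$, drop the index $n$ from $f^n_v$, and set $g_v:=Q_tf_v$. For $k\ge0$, set
$$\delta_k:=\iint|f_u(x)-g_{Z_k}(x)|\,\mathbf P_{x,u}(dZ)\,\Pp(dx).$$
By \eqref{mtp} and reversibility,
$$\sum_{o\in O}\Ee\Big[\sum_vp^k_x(o,v)\,|f_v-g_v|\Big]=\sum_{o\in O}\Ee|f_o-g_o|.$$
Moreover, $Z_k$ is connected to $u$ and lies in the ball of $\mathcal G$ of radius $k$ around $u$. Hence \eqref{asym} gives, for every $k$,
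\begin{equation}\label{delta}
\limsup_n\delta_k\le\varepsilon(t):=\sum_{o\in O}\limsup_n\|f^n_o-Q_tf^n_o\|_2.
\end{equation}

The kernels $p_x$ and $p_{x^e}$ coincide outside the rows of the endpoints of $e$. Besides, $p_x\le2p_{x^e}$, because holding probabilities are at least $1/2$ and the other entries can only increase. A finite trajectory that spends at most $J$ units of time at the endpoints of $e$ is thus at most $2^J$ times more likely under $\mathbf P_{x,u}$ than under $\mathbf P_{x^e,u}$. Together with \eqref{me}, this gives
$$\int_{A_J}|f_u(x)-g_{Z_k}(x)|\,d\nu\le\delta_k\qquad\text{and}\qquad\int_{A_J}|f_u(x^e)-g_{Z_k}(x^e)|\,d\nu\le2^J\delta_k.$$
By the triangle inequality,
\begin{equation}\label{triangle}
I_n\le\nu(A_J^c)+(1+2^J)\,\delta_k+\int_{A_J}|\nabla_eg_{Z_k}|\,d\nu.
\end{equation}

Let $z$ be an endpoint of $e$. We use in turn \eqref{green}, then \eqref{mtpY} after moving $z$ into $O$, and then \eqref{spectral}:
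\begin{align*}
\sum_{k\ge0}\int_{A_J}(\nabla_eg_{Z_k})^2\,d\nu&\le J\int\sum_v\frac{w(v)}{w(u)}\,(\nabla_eg_v)^2\,dm_e\\
&\le2J\,\frac{w(z)}{w(u)}\sum_{o\in O}\En(g_o)\le\frac{cJ}t,
\end{align*}
where $c:=|O|\,w(z)/w(u)$. Average \eqref{triangle} over $0\le k<\ell$. By the Cauchy--Schwarz inequality and \eqref{delta},
$$\limsup_nI_n\le\nu(A_J^c)+(1+2^J)\,\varepsilon(t)+\left(\frac{cJ}{t\ell}\right)^{1/2}.$$
Let $\ell\to\infty$, then $t\to0$ using Proposition~\ref{stable}, and then $J\to\infty$.
\end{proof}

\subsection{The strong indistinguishability theorem}

\begin{thm}\label{main}
Let $\G$ be a closed quasi-transitive group of automorphisms of an infinite, connected, locally finite graph. The heavy clusters of every $\G$-invariant insertion-tolerant percolation, with or without scenery, are strongly indistinguishable.
\end{thm}

\begin{proof}
Let $u$ and $v$ be two vertices. If $N=1$ and their clusters are heavy, then $u\conn v$, and this case is dealt with by the definition of an asymptotic cluster property. By Lemma~\ref{number}, it remains to prove that $f^n_u-f^n_v$ tends to $0$ in probability on $H_u\cap H_v$.

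Let $F=\{e_1,\dots,e_k\}$ be a path from $u$ to $v$, and set $F_j:=\{e_1,\dots,e_j\}$. The law of $x^{F_j}$ is absolutely continuous with respect to $\Pp$, and $x^{F_j}\in H_u$ for almost every $x\in H_u$. By Proposition~\ref{pivotal}, $f^n_u(x^{F_{j+1}})-f^n_u(x^{F_j})$ tends to $0$ in probability on $H_u$. Summing over $j$, so does $f^n_u(x^F)-f^n_u(x)$. Likewise, $f^n_v(x^F)-f^n_v(x)$ tends to $0$ in probability on $H_v$. Finally, $u$ and $v$ are connected in $x^F$, so $f^n_u(x^F)-f^n_v(x^F)$ tends to $0$ in probability, by \eqref{asym} and absolute continuity.
\end{proof}

Constant sequences give the answer to \cite[Question 3.17]{ls}.

\begin{coro}\label{classic}
Under the assumptions of Theorem~\ref{main}, for every cluster property, almost surely either all heavy clusters satisfy it or none of them does.
\end{coro}

\begin{rem}
In Theorem~\ref{main}, one cannot replace ``heavy'' with ``infinite'', nor insertion-tolerance with deletion-tolerance: in both cases, even Corollary~\ref{classic} fails, as observed in \cite[Section 3]{ls}. Nor can one replace insertion-tolerance with classic indistinguishability, by \cite[Theorem 3.12]{m}.
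\end{rem}

\subsection{Complements on strong ergodicity}

\textsc{In this subsection, $\mathcal G$ is a Cayley graph of a finitely generated group $\G$, and $\Pp$ is atomless.}

\vspace{0.3cm}

Let $\rho$ be a vertex, and let $X_\infty$ be the event that its cluster is infinite. The \emph{cluster equivalence relation restricted to its infinite locus} is the relation $R$ on $X_\infty$ that identifies $x$ with $\gamma^{-1}x$ whenever $\rho\conn\gamma\rho$ in $x$. We endow $X_\infty$ with the conditional probability measure.

A sequence $(B_n)$ of events is \emph{asymptotically invariant} under a group of transformations if the probability of $\phi(B_n)\triangle B_n$ tends to $0$ for each element $\phi$ of the group. An action is \emph{strongly ergodic} if, for every such sequence, the probabilities of the $B_n$ accumulate only at $0$ and $1$. The relation $R$ is strongly ergodic if this holds for the group $[R]$ of Borel automorphisms whose graph is included in $R$.

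\begin{thm}[Martineau, {\cite[Theorem 3.10]{m}}]\label{martineau}
Assume that $\G\acts(X,\Pp)$ is strongly ergodic and that $\Pp[X_\infty]>0$. Then $R$ is strongly ergodic if and only if the infinite clusters are strongly indistinguishable.
\end{thm}

The \emph{tail $\sigma$-algebra} $\mathcal T$ is the intersection, over $F\Subset E$, of the $\sigma$-algebras generated by the scenery and the states of the edges outside $F$.

\begin{thm}\label{erg}
Assume that $\G$ is non-amenable and that the insertion-tolerant percolation $\Pp$ almost surely has an infinite cluster. The following assertions are equivalent:
\begin{enumerate}
\item[(i)] the relation $R$ is strongly ergodic,
\item[(ii)] the action $\G\acts(X,\Pp)$ is strongly ergodic,
\item[(iii)] the action $\G\acts(X,\mathcal T,\Pp)$ is strongly ergodic.
\end{enumerate}
\end{thm}

\begin{proof}
Theorems~\ref{main} and~\ref{martineau} show that (ii) implies (i). Assume (i), and let $(B_n)$ be asymptotically $\G$-invariant. An element of $[R]$ coincides with elements of $\G$ on the pieces of a countable partition, so $(B_n\cap X_\infty)$ is asymptotically $[R]$-invariant. After replacing some of the $B_n$ with their complements, $\Pp[B_n\cap X_\infty]$ tends to $0$. So does $\Pp[B_n\cap\gamma X_\infty]$, for every $\gamma$. The sets $\gamma X_\infty$ cover almost all of $X$, hence $\Pp[B_n]$ tends to $0$. This proves (ii).

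Clearly, (ii) implies (iii). For the converse, we first identify the kernel of $\Delta$. A $\mathcal T$-measurable function has zero gradient. Conversely, if $\nabla f=0$, then $f(x^F)=f(x)$ almost surely for every $F\Subset E$. Taking finite sets $F_k$ that increase to $E$, we see that $f$ is almost surely equal to the $\mathcal T$-measurable function $\limsup_kf(x^{F_k})$. Letting $t\to\infty$ in \eqref{spectral} thus gives
$$\|T_\infty f\|=\|f-\Ee[f\,|\,\mathcal T]\|_2.$$

For $z\in V$, let $\varphi_f(z)$ be the norm of the restriction of $T_\infty f$ to the triples $(s,x,e)$ with $e\ni z$. Then
$$\|\varphi_f\|_{\ell^2(V)}^2=2\,\|T_\infty f\|^2,\qquad\varphi_{\gamma f}=\gamma\varphi_f,\qquad|\varphi_f-\varphi_g|\le\varphi_{f-g}.$$
Let $\Lambda$ be a finite generating set of $\G$. Since $\G$ is non-amenable and $\ell^2(V)$ is its regular representation, there is a constant $C$ such that every $\varphi\in\ell^2(V)$ satisfies $\|\varphi\|_{\ell^2(V)}^2\le C\sum_{\gamma\in\Lambda}\|\gamma\varphi-\varphi\|_{\ell^2(V)}^2$. Applying this to $\varphi_f$ yields
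$$\|f-\Ee[f\,|\,\mathcal T]\|_2^2\le C\sum_{\gamma\in\Lambda}\|\gamma f-f\|_2^2.$$
Consequently, if $(B_n)$ is asymptotically $\G$-invariant, the tail events $B_n':=\{\Pp[B_n\,|\,\mathcal T]>1/2\}$ satisfy $\Pp[B_n\triangle B'_n]\to0$. They are then asymptotically invariant too, and (iii) implies (ii).
\end{proof}

\begin{coro}
On a non-amenable Cayley graph, every tail-trivial invariant insertion-tolerant percolation that is atomless and produces an infinite cluster has a cluster equivalence relation that is strongly ergodic on its infinite locus.
\end{coro}

\end{document}
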